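\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=(\arabic*), itemsep=0.5ex}
\DeclareMathOperator{\mroot}{\mathsf{root}}
\newcommand{\bsigma}{\boldsymbol{\sigma}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{ques}{Question}

\title{The structure of subshifts of arbitrary complexity\\ and the finitary $\cS$-adic conjecture}
\author{Claude}
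\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $\cS$-adic conjecture asks for a description of linear word complexity by infinite compositions of substitutions.
Espinoza gave one for minimal subshifts. It may need infinitely many substitutions, and its constants are superexponential in the slope of the complexity.
We prove a structure theorem for every subshift, in which the size of the $n$-th level recovers the complexity at scale $2^n$ up to absolute constants.
It yields Espinoza's conditions with an optimal, linear dependence on the slope, and it determines exactly which subshifts satisfy them.
We then prove the conjecture in its original form, for arbitrary sequences and a finite set of substitutions, with a condition that involves only lengths.
We also answer a question of Espinoza on bounded alphabets.
\end{abstract}

\section{Introduction}

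\subsubsection*{Structure theorems}

Many families of subshifts are best understood by cutting their points into longer and longer words.
The model is the description of Sturmian sequences by Morse and Hedlund \cite{MH40}.
Such a description is recorded by a \emph{directive sequence} $\bsigma=(\sigma_n\colon\cA_{n+1}\to\cA_n^+)_{n\ge0}$ of morphisms between finite alphabets.
The words of level $n$ are the images of letters under $\sigma_{[0,n)}=\sigma_0\cdots\sigma_{n-1}$, and these words generate a subshift.

Let $p_X(N)$ be the number of words of length $N$ in a subshift $X$.
We say that $X$ has \emph{linear complexity} if $\limsup p_X(N)/N<\infty$, and \emph{nonsuperlinear complexity} if $\liminf p_X(N)/N<\infty$.
The same terms apply to a single sequence.
The following problem, attributed to Host in \cite{Fer96}, is known as the $\cS$-adic conjecture. We use the formulation of \cite{DLR13}.

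\begin{ques}\label{q:main}
Is there a condition $C$ such that a sequence has linear complexity if and only if it is generated by a directive sequence that takes values in a finite set $\cS$ and satisfies $C$?
\end{ques}

Ferenczi \cite{Fer96} showed that minimal subshifts of linear complexity can be generated with finitely many morphisms.
Durand \cite{Dur03} characterized the linearly recurrent ones, and Leroy \cite{Ler14} those with $p_X(N+1)-p_X(N)\le2$.
The closest earlier work is that of Espinoza \cite{Esp23}.
Write $\mroot w$ for the shortest word of which $w$ is a power, put $\cR_n=\mroot\sigma_{[0,n)}(\cA_n)$, and consider the following conditions, with $K$ independent of $n$:
\begin{enumerate}[label=$(\cP_{\arabic*})$]
\item $\#\cR_n\le K$;
\item $|\sigma_{[0,n)}(a)|\le K|\sigma_{[0,n)}(b)|$ for all $a,b\in\cA_n$;
\item $|\sigma_n(a)|\le K$ for all $a\in\cA_{n+1}$.
\end{enumerate}
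Espinoza proved that a \emph{minimal} subshift has linear complexity if and only if it is generated by a sequence satisfying $(\cP_1)$--$(\cP_3)$, and that $(\cP_1)$ and $(\cP_2)$ characterize nonsuperlinear complexity in the same way.
When $p_X(N)\le dN$, his constants are $d^{O(d)}$ in $(\cP_1)$ and $d^{O(d^3)}$ in $(\cP_2)$ and $(\cP_3)$.
He also showed that such a sequence cannot always be taken from a finite set of morphisms.

Our first theorem assumes nothing about the dynamics or the complexity.
Let $\cT_n$ be the set of pairs of \emph{distinct} words of the form $(\mroot\sigma_{[0,n)}(a),\mroot\sigma_{[0,n)}(b))$, where $ab$ occurs in the level $n$ subshift of $\bsigma$ (see Section~\ref{sec:prelim}).
The \emph{size} of level $n$ is
\[
s_n=\sum_{u\in\cR_n}|u|+\langle\sigma_{[0,n)}\rangle\cdot\#\cT_n,
\]
where $\langle\sigma\rangle$ is the least length of the image of a letter.
Let $\iota(X)$ be the number of periodic orbits that are open in $X$.
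If $X$ has a dense orbit, then $\iota(X)\le1$.

\begin{theo}\label{t:main}
Every subshift $X$ is generated by a directive sequence $\bsigma$ that is recognizable at all nonperiodic points and satisfies, for every $n\ge0$:
\begin{enumerate}
\item $2^n\le|\sigma_{[0,n)}(a)|\le7\cdot2^n$ for $a\in\cA_n$, and $|\sigma_n(a)|\le14$ for $a\in\cA_{n+1}$;
\item $p_X(2^n)\le s_n\le46\,p_X(70\cdot2^n)$;
\item $\#\cR_n\le16\cdot2^{-n}p_X(70\cdot2^n)+2\iota(X)$.
\end{enumerate}
\end{theo}

This characterizes the class $p_X=O(f)$ for every doubling function $f$ (Corollary~\ref{c:growth}).
It also gives the exact range of Espinoza's conditions.

\begin{theo}\label{t:linear}
Let $X$ be any subshift.
\begin{enumerate}
\item $X$ is generated by a sequence satisfying $(\cP_1)$--$(\cP_3)$ if and only if it has linear complexity and finitely many periodic orbits.
If $p_X(N)\le dN$ for all $N$, the three constants can be taken to be $1120d+2\iota(X)$, $7$ and $14$.
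\item $X$ is generated by a sequence satisfying $(\cP_1)$ and $(\cP_2)$ if and only if it has nonsuperlinear complexity and finitely many periodic orbits.
If $p_X(N)\le dN$ for infinitely many $N$, the constants can be taken to be $2240d+2\iota(X)$ (for $n\ge1$) and $7$.
\end{enumerate}
The sequences can be chosen recognizable at all nonperiodic points.
If $X$ has a dense orbit, the requirement on periodic orbits follows from the one on complexity.
\end{theo}

We have not optimized the numerical constants, but the linear dependence on $d$ is optimal, even for minimal subshifts (Proposition~\ref{p:sharp}).
The requirement on periodic orbits cannot be dropped.
The closure of the union of the orbits of $(10^{2^k-1})^\Z$, $k\ge0$, has infinitely many of them, and its complexity is at most $N+1+\sum_{2^k<N}2^k\le3N$.

We return to Question~\ref{q:main}.
Given a finite alphabet $\cD$, let $\cS_\cD$ be the finite set of morphisms
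\[
C_{c,a}\colon c\mapsto a,\qquad E_{c,a}\colon c\mapsto ca\qquad(a,c\in\cD,\ a\ne c),
\]
each of which fixes the letters other than $c$.
A \emph{move} is a product
\[
\mu=C_{c,a}E_{c,a}^{\,i-1}E_{c,b}^{\,j}\colon c\mapsto a^ib^j\qquad(c\notin\{a,b\},\ i,j\ge1).
\]
Call a directive sequence in $\cS_\cD$ \emph{geometric} if it is obtained by writing out a sequence of moves $\mu_t\colon c_t\mapsto a_t^{i_t}b_t^{j_t}$ for which there are $K\ge1$ and $\theta>1$ with
\begin{equation}\label{eq:geo}
|\mu_{[0,t)}(a_t^{i_t})|,\ |\mu_{[0,t)}(b_t^{j_t})|\in[K^{-1}\theta^t,K\theta^t]\qquad\text{for all }t\ge0.
\end{equation}
Below, $\cD$ may be larger than the alphabet of the sequence or subshift.

\begin{theo}\label{t:finitary}
\begin{enumerate}
\item A subshift $X$ has linear complexity and finitely many periodic orbits if and only if it is generated by a geometric sequence in some $\cS_\cD$.
If $p_X(N)\le dN$ for all $N$, with $d$ an integer, one can take $\#\cD=560d+2\iota(X)+1$.
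\item A one-sided sequence has linear complexity if and only if it is generated by a geometric sequence in some $\cS_\cD$.
\end{enumerate}
\end{theo}

Question~\ref{q:main} does not say which conditions are admissible, so the form of \eqref{eq:geo} matters.
It refers only to lengths, which can be computed from the incidence matrices, and it requires no knowledge of subwords or roots.
Theorem~\ref{t:finitary} is consistent with Espinoza's negative result because a geometric sequence may keep a short word for later use, so that $(\cP_2)$ fails.

Espinoza asked whether bounded alphabets can be combined with $(\cP_2)$ in the nonsuperlinear case, where $(\cP_3)$ is not required \cite[section ``Bounded alphabet structures'']{Esp23}.
They cannot.

\begin{theo}\label{t:negative}
There is a minimal subshift of linear complexity such that every directive sequence that generates it and satisfies $(\cP_2)$ has $\#\cA_n\to\infty$.
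\end{theo}

\subsubsection*{Strategy of the main proofs}

We recode $X$ repeatedly by merging neighboring letters.
At level $n$, every letter stands for at most $7\cdot2^n$ symbols, and every run of equal letters stands for at least $2^n$.
Short runs are merged in pairs, counting from the local minima of an order on the alphabet.
The range of this rule has no absolute bound, but the only information it needs from far away is one parity bit.
For a random order, that bit can be read from a short window with very high probability.
As a result, all the recodings together increase the complexity by a factor of at most $2$, after a bounded change of scale.

The merging procedure is a form of \emph{locally consistent parsing}, a technique from text compression.
Merging runs and pairs is the basis of Je\.z's recompression \cite{Jez15}.
Kociumaka, Navarro and Prezza \cite{KNP23} used restricted recompression, due to Kociumaka, Radoszewski, Rytter and Wale\'n, to bound the run-length grammar size of a finite word in terms of its subword complexity.
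Cutting at local minima of a random order is used for the same purpose in \cite{KNO22}.
Those parsings allow short phrases.
What we add is a lower bound on every run, which $(\cP_2)$ needs, and the estimate of Lemma~\ref{l:count}, which controls all levels at once.
Counting roots, and cutting runs into standard parts and a remainder, are ideas from \cite{Esp23}.

\subsubsection*{Organization of the paper}

Section~\ref{sec:prelim} fixes the notation and Section~\ref{sec:codings} builds the codings.
Theorems~\ref{t:main} and~\ref{t:linear} are proved in Section~\ref{sec:main}, and Theorems~\ref{t:finitary} and~\ref{t:negative} in Section~\ref{sec:bounded}.
Section~\ref{sec:apps} contains two applications.

\section{Preliminaries}\label{sec:prelim}

\subsection{Words and subshifts}

A subshift is a nonempty closed set $X\subseteq\cA^\Z$ with $S(X)=X$, where $\cA$ is finite and $S$ is the shift.
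We assume that all letters of $\cA$ occur in $X$, and write $\cL(X)$ for the set of words that occur in $X$.
A finite set of words $\cW$ \emph{tiles} $X$ if every point of $X$ is a bi-infinite concatenation of words of $\cW$.
A \emph{run} of a word or sequence is a maximal interval of equal letters. It may be infinite.

\subsection{Morphisms and $\cS$-adic subshifts}

All morphisms are nonerasing.
A \emph{$\sigma$-factorization of $x$ in $Y$} is a pair $(k,y)$ with $y\in Y$, $x=S^k\sigma(y)$ and $0\le k<|\sigma(y_0)|$.
It cuts $x$ into images of letters, so each position is \emph{covered} by one letter of $y$.

For a directive sequence $\bsigma$, put $\sigma_{[n,q)}=\sigma_n\cdots\sigma_{q-1}$.
The \emph{level $n$ subshift} $X^{(n)}$ consists of the points of $\cA_n^\Z$ each of whose subwords occurs in some $\sigma_{[n,q)}(a)$ with $q>n$ and $a\in\cA_q$.
We say that $\bsigma$ \emph{generates} $X^{(0)}$.
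By compactness \cite[Lemma 4.2]{BSTY19},
\begin{equation}\label{eq:desub}
X^{(n)}=\bigcup_{k\in\Z}S^k\sigma_{[n,q)}(X^{(q)})\qquad(n<q).
\end{equation}
The sequence is \emph{recognizable at} $x\in X^{(0)}$ if, for every $n$, the point $x$ has exactly one $\sigma_{[0,n)}$-factorization in $X^{(n)}$.
As in \cite{DLR13}, $\bsigma$ generates a one-sided sequence $u$ if there are letters $e_n\in\cA_n$ such that the words $\sigma_{[0,n)}(e_n)$ have lengths tending to infinity and converge to $u$.

\subsection{The complexity function}

Let $\cU$ be a finite set of nonempty words.
A \emph{$(\cU,N)$-block} is a power $u^j$ of length at least $N$, with $u\in\cU$.

\begin{lem}\label{l:blocks}
\begin{enumerate}
\item Let $\cT\subseteq\cU^2$. Consider the concatenations of $(\cU,N)$-blocks in which consecutive blocks $u^i,v^j$ satisfy $u=v$ or $(u,v)\in\cT$.
At most $\sum_{u\in\cU}|u|+N\#\cT$ words of length $N$ occur in them.
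\item Suppose that, for arbitrarily large $N$, there is a set $\cU$ with $\#\cU\le r$ such that every word of $\cL(X)$ occurs in a concatenation of $(\cU,N)$-blocks.
Then $X$ has at most $r$ periodic orbits.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A word of length $N$ meets at most two blocks.
Either it occurs in a power of some $u$, which leaves $|u|$ possibilities, or it is determined by a pair in $\cT$ and the position of the junction.

(2) Take finitely many periodic orbits. They are disjoint closed sets, so for large $N$ no word of length $N$ occurs in two of them.
Every block can be cut into blocks of length less than $2(N+\max_{u\in\cU}|u|)$.
Hence every point of $X$ contains a whole block, and so contains the prefix of length $N$ of $uuu\cdots$ for some $u\in\cU$.
Different orbits need different words $u$.
\end{proof}

By \eqref{eq:desub} and Lemma~\ref{l:blocks}(1), every directive sequence generating $X$ satisfies
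\begin{equation}\label{eq:lower}
p_X(\langle\sigma_{[0,n)}\rangle)\le s_n .
\end{equation}

\section{The codings}\label{sec:codings}

This section proves the following proposition.
In it, the \emph{weight} of a word $w$ over $\cB_n$ is $\|w\|=|\tau_{[0,n)}(w)|$, and $t_n$ is the number of words $bc\in\cL(Z_n)$ with $b,c\in\cB_n$ and $b\neq c$.

\begin{prop}\label{p:codings}
Let $X$ be a subshift.
There are subshifts $Z_n\subseteq\cB_n^\Z$, with $Z_0=X$, and morphisms $\tau_n\colon\cB_{n+1}\to\cB_n^+$ such that, for all $n\ge0$:
\begin{enumerate}
\item $Z_n=\bigcup_kS^k\tau_n(Z_{n+1})$, and every $x\in X$ has exactly one $\tau_{[0,n)}$-factorization in $Z_n$.
\item Letters of $\cB_n$ have weight at most $7\cdot2^n$, and runs in points of $Z_n$ have weight at least $2^n$.
\item $\tau_n$ is injective on letters. If $b\in\cB_{n+1}$ and $\|b\|<2^{n+1}$, then $\tau_n(b)$ is a letter.
Otherwise $\tau_n(b)$ is a product of at most three powers of letters, each of weight at least $2^n$.
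\item If $x\in X$ is not periodic and $i\in\Z$, then for infinitely many $q$ the letter of $\cB_q$ covering position $i$ has weight at least $2^q$.
\item Both $\sum_{b\in\cB_n}\|b\|$ and $2^nt_n$ are at most $2p_X(70\cdot2^n)$, and $\#\cB_n\le2t_n+\iota(X)$.
\end{enumerate}
\end{prop}

\subsection{Construction of the codings}

Item (2) holds for $n=0$.
Suppose that level $n$ has been built and satisfies Item (2).
Put $\ell=2^n$ and $m(b)=\lceil\ell/\|b\|\rceil$ for $b\in\cB_n$.
A run of $b$ has at least $m(b)$ letters, and
\begin{equation}\label{eq:m}
\|b\|<2\ell\quad\Longrightarrow\quad\ell\le m(b)\|b\|<2\ell.
\end{equation}
Fix a total order $\prec$ on $\cB_n$, to be chosen later.
We partition each $z\in Z_n$ in three steps.

\medskip\noindent\emph{Step 1: pieces.}
Consider a run of $J\le\infty$ letters $b$, and let $m=m(b)$.
\begin{itemize}
\item If $\|b\|\ge2\ell$, each letter of the run is a piece.
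\item If $\|b\|<2\ell$ and $J<6m$, the run is one piece.
\item If $\|b\|<2\ell$ and $J\ge6m$, then at each end of the run, if that end exists, the $2m$ outermost letters form a piece.
Each remaining letter is a piece, called a \emph{core letter}.
\end{itemize}
A piece is \emph{small} if it is a whole run of weight less than $2\ell$.
Every run of weight less than $2\ell$ is a small piece.
By \eqref{eq:m}, a piece that is neither small nor a core letter has weight in $[2\ell,12\ell)$.
Pieces do not depend on $\prec$.

\medskip\noindent\emph{Step 2: stretches.}
A small piece is a \emph{local minimum} if both its neighbors are small and their letters are larger than its own.
It is an \emph{anchor} if it is a local minimum or if the preceding piece is not small.
A \emph{stretch} consists of an anchor and the longest following sequence of small pieces that are not anchors.
The pieces of a stretch have \emph{indices} $0,1,2,\dots$ from left to right.

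\medskip\noindent\emph{Step 3: groups.}
Cut each stretch of at least two pieces into pairs, from left to right, ending with a triple if the number of pieces is odd.
Attach each stretch of one piece to the preceding piece.
Leave all other pieces alone.
The resulting words are the \emph{groups} of $z$.

\medskip
Let $\cB_{n+1}\subseteq\cB_n^+$ be the set of words that occur as groups, and let $\tau_n$ be the inclusion.
Let $Z_{n+1}$ be the set of sequences of groups of points of $Z_n$, with every choice of origin.

\subsection{Basic properties of the codings}

\begin{lem}\label{l:groups}
Every small piece belongs to exactly one stretch, and a stretch has fewer than $2\#\cB_n$ pieces.
Every group is either a single core letter, or a product of at most three non-core pieces with total weight in $[2\ell,14\ell)$.
Level $n+1$ satisfies Item (2) of Proposition~\ref{p:codings}, and $\tau_n$ satisfies Item (3).
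\end{lem}

\begin{proof}
Consecutive small pieces are different runs, so they have different letters.
If a sequence of consecutive small pieces has no local minimum in its interior, its letters first increase and then decrease.
It therefore has fewer than $2\#\cB_n$ terms. This proves the first assertion.

The piece after a local minimum is small and is not an anchor.
So a stretch of one piece is preceded by a piece that is not small.
That piece is not a core letter, because a core letter is followed by a piece of the same run.
Thus a group other than a core letter consists either of two or three small pieces, or of one piece of weight in $[2\ell,12\ell)$ followed by at most one small piece.
Small pieces have weight in $[\ell,2\ell)$, which gives the bounds and Item (3).

Finally, the core letters $b$ of a run are consecutive, and there are at least $2m(b)$ of them.
Hence every run of groups has weight at least $2\ell$.
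\end{proof}

To count words, we put all levels on the same scale.
Replace each letter $b$ of a point of $Z_n$ by $(b,0)(b,1)\cdots(b,\|b\|-1)$, and let $\widehat Z_n$ be the subshift formed by all shifts of the resulting sequences.
Its points correspond bijectively to the pairs $(k,z)$ with $z\in Z_n$ and $0\le k<\|z_0\|$.
Letters, runs, pieces and groups now occupy intervals whose lengths are their weights.
Let $P_n$ be the complexity function of $\widehat Z_n$, so that $P_0=p_X$.

Grouping defines a bijection $\Phi\colon\widehat Z_n\to\widehat Z_{n+1}$ that commutes with the shift.
Its inverse forgets the groups.

\begin{lem}\label{l:local}
Let $y\in\widehat Z_n$ and $i\in\Z$.
The word $y_{[i-8\ell,i+8\ell)}$ determines whether a piece starts at $i$, whether that piece and the preceding one are small, and whether that piece is an anchor.
Together with the parity of the index of that piece, when it is small, the word also determines whether a group starts at $i$.
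\end{lem}

\begin{proof}
A boundary between two runs, or next to a letter of weight at least $2\ell$, is a boundary between pieces.
Consider a boundary between two letters of a run of $b$, where $\|b\|<2\ell$.
Suppose that the run has $\alpha$ letters on its left and $\beta$ on its right, and let $m=m(b)$.
This boundary separates pieces exactly when $\alpha,\beta\ge2m$ and $\alpha+\beta\ge6m$.
That depends only on $\min(\alpha,4m)$ and $\min(\beta,4m)$, and $4m\|b\|<8\ell$.

Whether a piece is small can be seen within distance $2\ell$ of either of its ends.
A piece that is not small always starts a group.
A small piece starts a group exactly when its index is even and the next piece is small and not an anchor.
The tests for anchors involve only the preceding piece and at most three consecutive small pieces starting at $i$, so they stay within distance $6\ell$ of $i$.
\end{proof}

Since stretches have bounded length, $\Phi$ is a sliding block code.
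In particular $Z_{n+1}$ is a subshift.
The next lemma is the main estimate.

\begin{lem}\label{l:count}
Let $N\ge1$, $h\ge2$ and $N'=N+(48+4h)\ell$.
There is a nonnegative function $F$ of the order $\prec$ such that
\[
P_{n+1}(N)\le P_n(N')+F(\prec),
\]
and the average of $F$ over all orders is at most $\frac{2}{h!}P_n(N')$.
\end{lem}

\begin{proof}
For $y\in\widehat Z_n$, let $W$ be its restriction to $[-(24+4h)\ell,N+24\ell)$, a word of length $N'$.
Groups have weight less than $14\ell$.
So $\Phi(y)_{[0,N)}$ is determined by $W$ and the starting points of groups in $I=[-14\ell,N+14\ell]$.

Let $Q$ be the piece containing position $-14\ell-1$.
By Lemma~\ref{l:local}, $W$ shows all the pieces that start in $I$, and which of them are small and which are anchors.
It also shows whether $Q$ is small.
If $Q$ is not small, the indices of the small pieces starting in $I$ are therefore determined.
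If $Q$ is small, their parities are determined by $W$ and the parity of the index of $Q$.
Thus each $W$ is compatible with at most two words $\Phi(y)_{[0,N)}$.

Call $W$ \emph{bad} if $Q$ and the $2h-1$ pieces before it are all small and this sequence of $2h$ pieces has no local minimum in its interior.
Any sequence of at most $2h$ small pieces ending with $Q$ starts at or after $-(14+4h)\ell$, so badness depends only on $W$ and $\prec$.
If $Q$ is small and $W$ is not bad, then $W$ shows the anchor of the stretch of $Q$, and hence the index of $Q$.
So a word $W$ that is not bad is compatible with only one word $\Phi(y)_{[0,N)}$.
We let $F(\prec)$ be the number of bad words.

Fix $W$ and choose $\prec$ uniformly at random.
If the $2h$ pieces are small, their letters do not depend on $\prec$.
For $W$ to be bad, the first $h$ letters must be strictly increasing or the last $h$ strictly decreasing.
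Each of these events has probability at most $1/h!$.
\end{proof}

\subsection{Proof of Proposition \ref{p:codings}}

We first choose the orders.
For $0\le n\le q$, put
\[
N_{q,n}=2^{q+1}+\sum_{j=1}^{q-n}(60+4j)2^{q-j}.
\]
Then $N_{q,q}=2^{q+1}$ and $N_{q,0}\le70\cdot2^q$.

Suppose that level $n$ has been built.
For each $j\ge1$, apply Lemma~\ref{l:count} with $q=n+j$, $N=N_{q,n+1}$ and $h=j+3$, so that $N'=N_{q,n}$.
By Markov's inequality, the proportion of orders for which
\begin{equation}\label{eq:step}
P_{n+1}(N_{n+j,n+1})\le\Bigl(1+\frac{2^{j+2}}{(j+3)!}\Bigr)P_n(N_{n+j,n})
\end{equation}
fails is at most $2^{-j-1}$.
These proportions sum to at most $1/2$.
We choose an order for which \eqref{eq:step} holds for every $j\ge1$, and use it to build level $n+1$.

Now fix $q$ and multiply the inequalities \eqref{eq:step} with $n+j=q$.
Since $\sum_{j\ge1}2^{j+2}/(j+3)!=(e^2-19/3)/2<\log2$, we obtain
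\begin{equation}\label{eq:key}
P_q(2^{q+1})\le2p_X(70\cdot2^q).
\end{equation}

The maps $\Phi^{-1}$ compose to a conjugacy $\widehat Z_n\to X$, which sends $(k,z)$ to $S^k\tau_{[0,n)}(z)$.
This gives Item (1).
Items (2) and (3) are in Lemma~\ref{l:groups}.

Suppose that Item (4) fails for $x$ and $i$.
Then, at every late step $n$, position $i$ is covered by a core letter.
This letter always occupies the same interval $I$, and on each side it has equal letters of total weight at least $2^{n+1}$.
Hence $x$ has period $\#I$.

For Item (5), note that $\sum_b\|b\|=P_n(1)$.
Next take $bc\in\cL(Z_n)$ with $b\ne c$, and $k\in[1,2^n]$.
Some word of length $2^n+1$ in $\widehat Z_n$ has the junction of $b$ and $c$ between its positions $k-1$ and $k$.
By Item (2) this word contains no other boundary between runs, so it determines $(b,c,k)$.
Thus $2^nt_n\le P_n(2^n+1)$, and the first two bounds follow from \eqref{eq:key}.
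Finally, if a letter $b$ is never adjacent to a different letter, then $b^\Z$ is the only point of $Z_n$ containing it.
It then gives an open periodic orbit of $\widehat Z_n$, which is conjugate to $X$.
Hence $\#\cB_n\le2t_n+\iota(X)$. \qed

\section{Main theorems}\label{sec:main}

We keep the codings of Proposition~\ref{p:codings} and the notation $m(b)=\lceil2^n/\|b\|\rceil$ for $b\in\cB_n$.

\subsection{Construction of the directive sequence}

Without minimality, some word of $X$ might be cut at every level.
To recover such words, call a \emph{bridge of level $n$} any word $b^{m(b)}c^{m(c)}\in\cL(Z_n)$, where $b,c\in\cB_n$ may be equal.
Each half of a bridge has weight in $[2^n,7\cdot2^n]$.

\begin{lem}\label{l:bridge}
There is at least one bridge of level $n$.
Every $w\in\cL(X)$ with $|w|\le2^{n-1}$ occurs in $\tau_{[0,n)}(\beta)$ for some bridge $\beta$ of level $n$.
\end{lem}

\begin{proof}
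Consider a run of a letter $b$ and let $m=m(b)$.
If the run is followed by a letter $c$, then $b^mc^{m(c)}$ is a bridge by Proposition~\ref{p:codings}(2).
If it has no right end, $b^{2m}$ is a bridge.
In both cases $b^m$ is a prefix of a bridge.

Now let $b$ cover the first position of an occurrence of $w$, and let $J$ be the number of letters of its run from that one onward.
If $J\le m$, then $w$ occurs in the image of $b^mc^{m(c)}$.
If $J>m=1$, it occurs in the image of the bridge $bb$.
If $J>m\ge2$, then $(m-1)\|b\|\ge2^{n-1}$, so $w$ occurs in the image of $b^m$.
\end{proof}

Let
\[
\cA_n^\circ=\{b^j\in\cL(Z_n):b\in\cB_n,\ m(b)\le j<2m(b)\},
\]
regarded as an alphabet.
Its elements have weight in $[2^n,7\cdot2^n]$: if $m(b)=1$ then $j=1$, and otherwise \eqref{eq:m} applies.
Put $\cA_0=\cA_0^\circ=\cB_0$.
Let $\cA_{n+1}$ be the disjoint union of $\cA_{n+1}^\circ$ and the set of bridges of level $n$.

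Suppose that all runs of a word of $\cL(Z_n)$ have weight at least $2^n$.
We \emph{split} the word by cutting each run of a letter $b$ into copies of $b^{m(b)}$ followed by one last part $b^j$, with $m(b)\le j<2m(b)$.
The result is a word over $\cA_n^\circ$.
Bridges of level $n$ can be split.
So can $\tau_n(a)$ for $a\in\cA_{n+1}^\circ$, by Proposition~\ref{p:codings}(3).
Define $\sigma_n(a)$ to be the splitting of $a$ in the first case, and of $\tau_n(a)$ in the second.
By induction,
\begin{equation}\label{eq:images}
\sigma_{[0,n)}(a)=\begin{cases}\tau_{[0,n)}(a)&\text{if }a\in\cA_n^\circ,\\ \tau_{[0,n-1)}(a)&\text{if $a$ is a bridge of level $n-1$.}\end{cases}
\end{equation}
Likewise, for $q>n$ and $a\in\cA_q$, the word $\sigma_{[n,q)}(a)$ uses only letters of $\cA_n^\circ$, and it belongs to $\cL(Z_n)$ when read over $\cB_n$.
Consequently,
\begin{equation}\label{eq:flat}
\text{each point of $X^{(n)}$ lies in $(\cA_n^\circ)^\Z$ and, read over $\cB_n$, lies in $Z_n$.}
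\end{equation}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{t:main}]
By \eqref{eq:flat}, $X^{(0)}\subseteq X$.
Lemma~\ref{l:bridge} gives the reverse inclusion.
The bounds on $|\sigma_{[0,n)}(a)|$ follow from \eqref{eq:images}, and they imply $|\sigma_n(a)|\le7\cdot2^{n+1}/2^n=14$.

The lower bound in Item (2) follows from \eqref{eq:lower}.
Put $p=p_X(70\cdot2^n)$.
By \eqref{eq:images}, each element of $\cR_n$ is the root of the image of a letter of $\cB_n$, of a letter of $\cB_{n-1}$, or of one of the at most $t_{n-1}$ bridges of level $n-1$ with two different letters.
(For $n=0$ only the first case occurs.)
Proposition~\ref{p:codings}(5) gives
\[
\sum_{u\in\cR_n}|u|\le2p+2p+14\cdot2^{n-1}t_{n-1}\le32p
\]
and
\[
\#\cR_n\le2t_n+3t_{n-1}+2\iota(X)\le16\cdot2^{-n}p+2\iota(X).
\]
By \eqref{eq:flat}, $\#\cT_n\le t_n$, so $\langle\sigma_{[0,n)}\rangle\#\cT_n\le14p$.
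This proves Items (2) and (3).

It remains to prove recognizability.
Let $x$ be nonperiodic, and fix $n$ and a position $i$.
Choose $q>n$ such that the letter $b\in\cB_q$ covering $i$ has weight at least $2^q$.
By \eqref{eq:desub}, any $\sigma_{[0,n)}$-factorization of $x$ in $X^{(n)}$ comes from a $\sigma_{[0,q)}$-factorization in $X^{(q)}$.
By \eqref{eq:flat}, the latter becomes the unique $\tau_{[0,q)}$-factorization of $x$ when read over $\cB_q$.
Since $m(b)=1$, the only power of $b$ in $\cA_q^\circ$ is $b$ itself.
So the letter of $\cA_q$ covering $i$ is $b$, at a position determined by $x$.
The letter of $\cA_n$ covering $i$, and its position, can now be read from $\sigma_{[n,q)}(b)$.
As $i$ is arbitrary, the factorization is unique.
\end{proof}

\begin{lem}\label{l:scales}
If a directive sequence generates a subshift and satisfies $(\cP_2)$, then $\langle\sigma_{[0,n)}\rangle\to\infty$.
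If it also satisfies $(\cP_3)$, then for every $N\ge1$ there is $n$ with $N\le\langle\sigma_{[0,n)}\rangle\le K^2N$.
\end{lem}

\begin{proof}
Subshifts are nonempty, so the lengths of the words $\sigma_{[0,n)}(a)$ are unbounded.
By $(\cP_2)$, the nondecreasing sequence $\langle\sigma_{[0,n)}\rangle$ is unbounded too.
It starts at $1$, and under $(\cP_3)$ it grows by a factor of at most $K^2$ at each step.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:linear}]
Suppose that a sequence generating $X$ satisfies $(\cP_1)$ and $(\cP_2)$.
Then $s_n\le2K^2\langle\sigma_{[0,n)}\rangle$.
By \eqref{eq:lower} and Lemma~\ref{l:scales}, the complexity is nonsuperlinear, and under $(\cP_3)$ we have $p_X(N)\le2K^4N$.
Lemma~\ref{l:blocks}(2), with $\cU=\cR_n$, shows that $X$ has at most $K$ periodic orbits.

Conversely, assume only that $\iota(X)<\infty$, and take the sequence of Theorem~\ref{t:main}.
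If $p_X(N)\le dN$ for all $N$, it has the constants claimed in Item (1).
If $p_X(N)\le dN$ for infinitely many $N$, choose for each such $N\ge70$ the integer $n$ with $70\cdot2^n\le N<140\cdot2^n$.
Then $\#\cR_n\le2240d+2\iota(X)$.
Keep only these levels and level $0$, composing the morphisms between them.
By Lemma~\ref{l:bridge}, the new sequence still generates $X$.
Its level subshifts are contained in the old ones, so recognizability is preserved.

A subshift with a dense orbit has $\iota(X)\le1$, so the last assertion follows by combining the two directions.
\end{proof}

\subsection{Optimality}

\begin{prop}\label{p:sharp}
For every $r\ge2$ there is a minimal subshift $X$ with $p_X(N)\le9rN$ such that every finite set of words that tiles $X$ has at least $r$ distinct roots.
In particular, every directive sequence generating $X$ has $\#\cR_n\ge r$ for all $n$.
\end{prop}

\begin{proof}
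Use the alphabet $\Z/r\Z$ and put $k_n=4^{n+1}$.
Define $w_0(i)=i$ and
\[
w_{n+1}(i)=w_n(i)^{k_n}\,w_n(i+1)\,w_n(i)^{k_n}.
\]
Each $w_{n+r}(j)$ contains every $w_n(i)$, so these words generate a minimal subshift $X$ in which they all occur.
Let $h_n=|w_n(i)|$.
Since $w_{n+1}(i)$ begins and ends with $w_n(i)$, adjacent words $w_n(i)w_n(j)$ in the construction always have $j\in\{i,i\pm1\}$.

Given $N$, take the least $n$ with $k_nh_n\ge N$. Then $h_n\le3N$.
At most $r(h_n+N)$ words of length $N$ meet the central factor $w_n(i+1)$ of some $w_{n+1}(i)$.
The others occur in some $w_n(i)^{k_n}w_n(j)^{k_n}$ with $j\in\{i,i\pm1\}$, and there are at most $rh_n+2rN$ of them.
So $p_X(N)\le9rN$.

The frequency of the letter $i$ in $w_n(i)$ is at least $1-\sum_j(2k_j+1)^{-1}\ge5/6$.
If $\cW$ tiles $X$, then letting $n\to\infty$ shows that $i$ has frequency greater than $1/2$ in some word of $\cW$, and hence in its root.
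Different letters give different roots.
\end{proof}

\section{Bounded alphabet structures}\label{sec:bounded}

\subsection{Proof of Theorem \ref{t:finitary}}

Think of each $e\in\cD$ as a register that holds the word $W_t(e)=\mu_{[0,t)}(e)$ at time $t$.
The move $c\mapsto a^ib^j$ writes the product of the two \emph{factors} $W_t(a)^i$ and $W_t(b)^j$ into $c$, and changes no other register.
When the move is written out in $\cS_\cD$, the intermediate contents of $c$ are prefixes of this product.
So the moves and the written-out sequence generate the same subshift.

\medskip\noindent\emph{Geometric sequences have linear complexity.}
Assume \eqref{eq:geo}. Given $N$, let $t$ be least with $\theta^t\ge KN$, and put $\cU=W_t(\cD)$.
All words held up to time $t$ have length at most $2K\theta^t\le2K^2\theta N$.

Every word written by a move $\mu_{t'}$ with $t'\ge t$ is a concatenation of $(\cU,N)$-blocks.
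Indeed, consider one of its factors.
If the register used has not been overwritten since time $t$, the factor is a power of a word of $\cU$, and its length is at least $K^{-1}\theta^{t'}\ge N$.
Otherwise the factor is a concatenation of blocks by induction.

A word of the generated subshift, or of a generated one-sided sequence, occurs in arbitrarily long register contents.
It therefore occurs in such a concatenation.
By Lemma~\ref{l:blocks}, there are at most $(2K^2\theta\,\#\cD+(\#\cD)^2)N$ such words of length $N$, and the subshift has at most $\#\cD$ periodic orbits.

\medskip\noindent\emph{Construction for subshifts.}
Suppose that $p_X(N)\le dN$ and $\iota(X)<\infty$, and put $M=280d+\iota(X)$.
By Proposition~\ref{p:codings}(5), both $t_n$ and $\#\cB_n$ are at most $M$.
Take $\cD\supseteq\cB_0$ with $2M+1$ letters, and reserve one register outside $\cB_0$ as scratch space.

We proceed in rounds.
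At the start of round $n$, each $b\in\cB_n$ has its own register, holding $\tau_{[0,n)}(b)$.
These registers are not overwritten during the round.
We treat each $b\in\cB_{n+1}$ according to Proposition~\ref{p:codings}(3).
\begin{itemize}
\item If $\tau_n(b)$ is a letter $c$, then $b$ inherits the register of $c$. No two letters inherit the same register.
\item If $\tau_n(b)=c^J$ with $J\ge2$, one move writes its image into a free register, with exponents $\lceil J/2\rceil$ and $\lfloor J/2\rfloor$.
\item If $\tau_n(b)$ is a product of two or three powers of weight at least $2^n$, one or two moves write its image into a free register. The first of two moves writes into the scratch register.
\end{itemize}
Then we write the image of each bridge of level $n$ into the scratch register, using one move for each.

There are at most $t_n+\#\cB_n\le2M$ bridges, so the round has between $1$ and $4M$ moves.
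Repeating the last move changes nothing, so we may assume that it has exactly $4M$.
Every factor in round $n$ has length in $[2^n/3,14\cdot2^n]$.
Thus \eqref{eq:geo} holds with $\theta=2^{1/(4M)}$ and $K=14$.
Every word written belongs to $\cL(X)$, and by Lemma~\ref{l:bridge} every word of $\cL(X)$ occurs in a written word.
So the sequence generates $X$.

\medskip\noindent\emph{Construction for one-sided sequences.}
Let $u$ have linear complexity.
Take a new letter $\diamond$, put $x=\cdots\diamond\diamond\diamond.u$, and let $X$ be the orbit closure of $x$.
Then $p_X(N)\le p_u(N)+N$ and $\iota(X)\le1$, so the construction above applies to $X$.

The point $x$ is not periodic.
It therefore has a unique $\sigma_{[0,n)}$-factorization for each $n$, where $\bsigma$ is the sequence of Section~\ref{sec:main}, and the cuts of level $n+1$ are cuts of level $n$.
Choose a cut $g_n\in[8\cdot2^n,15\cdot2^n)$ of level $n$.
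Then $g_n<g_{n+1}$, and $x_{[g_n,g_{n+1})}$ is a product of at most $22$ words $\tau_{[0,n)}(b)^j$, each with length in $[2^n,7\cdot2^n]$.

Add two registers, to be written alternately.
At most $15$ initial moves write $x_{[0,g_0)}$ into one of them.
In round $n$, at most $22$ extra moves extend $x_{[0,g_n)}$ to $x_{[0,g_{n+1})}$, by appending these words one at a time.
The factors of the extra moves have lengths in $[2^n,30\cdot2^n]$.
After padding each round to $4M+22$ moves, the sequence is again geometric.
At every step, one of the two new registers holds the last completed prefix of $u$, and these prefixes converge to $u$. \qed

\medskip
Condition \eqref{eq:geo} compares unbounded integers.
We do not know whether it can be replaced by a condition checked by a finite automaton reading the directive sequence.

\subsection{Proof of Theorem \ref{t:negative}}

The idea is that many generic exponents cannot be encoded by a few words of comparable length.
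Counting arguments of this kind appear in \cite{Esp23} and \cite{KNP23}.
Here we arrange for the obstruction to be present at every large scale.

Let $k(0)=k(1)=0$. For $n\ge2$, let $k(n)$ be the largest power of $2$ not exceeding $n/2$.
Put $u_0=0$, $v_0=1$, $h_n=|u_n|$ and
\[
u_{n+1}=u_n\,u_{k(n)}^{e_n}\,v_n,\qquad v_{n+1}=v_nu_n.
\]
Given $e_0,\dots,e_{n-1}$, the exponent $e_n$ is chosen uniformly among the integers with $h_n\le e_nh_{k(n)}\le2h_n$.
By induction, $2h_n\le h_{n+1}\le4h_n$ and $h_n/4\le|v_n|\le h_n$.
So there are at least $2^{n-k(n)}\ge2^{n/2}$ choices for $e_n$.
Let $X$ be the subshift of sequences all of whose subwords occur in some $u_n$.

\medskip\noindent\emph{Minimality.}
Fix $n$, and take $n'>n$ such that $k(j)>n$ for all $j\ge n'$.
By induction, every $u_q$ and $v_q$ with $q>n$ is a concatenation of words $u_i,v_i$ with $n<i\le n'$.
Each of these contains $u_n$.
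Hence $X$ is minimal, and every $u_n$ belongs to $\cL(X)$.

\medskip\noindent\emph{Complexity.}
Let $\cU_n=\{u_n,v_n\}\cup\{u_{k(j)}:j\ge n,\ k(j)<n\}$.
This set has at most four elements, each of length at most $h_n$, and it depends only on $e_0,\dots,e_{n-1}$.
By induction, every $u_q$ and $v_q$ with $q\ge n$ is a concatenation of $(\cU_n,\lceil h_n/4\rceil)$-blocks.
For $N\le h_n/4$, Lemma~\ref{l:blocks} shows that at most $4h_n+12N$ words of length $N$ occur in such concatenations.
Taking the least $n$ with $h_n\ge4N$ gives $p_X(N)\le76N$.
It also follows that the words of $\cL(X)$ of length at most $h_n/4$ belong to a set $\cC_n$ that depends only on $e_0,\dots,e_{n-1}$ and has at most $2h_n^2$ elements.

\medskip\noindent\emph{Choice of the exponents.}
Fix an integer $K\ge1$, and put $r=8K+10$ and $t=4^{r+2}K+2$.
Let $F_{K,n}$ be the event that, for some set $\cW\subseteq\cC_n$ with $\#\cW\le K$, the word $u_{n+r}$ occurs in a concatenation of $t$ words of $\cW$.

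Condition on $e_0,\dots,e_{n-1}$.
Since $h_n\le4^n$, the number of words that occur in such concatenations is at most
\[
(2h_n^2)^K\,K^t\,(th_n)^2\le C_K2^{(4K+4)n},
\]
where $C_K$ depends only on $K$.
On the other hand, $u_{n+r}$ determines $e_n,\dots,e_{n+r-1}$ one after another.
Indeed, $u_{j+1}$ is a prefix of $u_{n+r}$, the word $u_{k(j)}$ begins with $0$, and $v_j$ begins with $1$.
So $e_j$ is the least $e\ge0$ for which $u_{n+r}$ has a $1$ at position $h_j+eh_{k(j)}$, counting from $0$.
Each value of $u_{n+r}$ therefore has conditional probability at most $2^{-rn/2}=2^{-(4K+5)n}$.

It follows that $F_{K,n}$ has probability at most $C_K2^{-n}$.
By the Borel--Cantelli lemma, we can fix the exponents so that, for every $K$, only finitely many of the events $F_{K,n}$ occur.

\medskip\noindent\emph{Conclusion.}
Suppose that $X$ is tiled by a set $\cW$ of at most $K$ words with lengths in $[L,KL]$.
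We may assume that $\cW\subseteq\cL(X)$.
Take the least $n$ with $h_n\ge4KL$.
Then $\cW\subseteq\cC_n$ and $|u_{n+r}|<4^{r+2}KL$, so $F_{K,n}$ occurs.
Thus $L$ is bounded in terms of $K$.

Now let $\bsigma$ generate $X$ and satisfy $(\cP_2)$.
The set $\sigma_{[0,n)}(\cA_n)$ tiles $X$, and $\langle\sigma_{[0,n)}\rangle\to\infty$ by Lemma~\ref{l:scales}.
So, for every large $K$, the inequality $\#\cA_n\le K$ holds for only finitely many $n$. \qed

\section{Applications}\label{sec:apps}

\subsection{Other complexity classes}

\begin{cor}\label{c:growth}
Let $f$ be a positive nondecreasing function with $f(2N)=O(f(N))$.
A subshift $X$ satisfies $p_X=O(f)$ if and only if it is generated by a directive sequence satisfying $(\cP_2)$, $(\cP_3)$ and $s_n=O(f(\langle\sigma_{[0,n)}\rangle))$.
\end{cor}

\begin{proof}
If $p_X=O(f)$, use Theorem~\ref{t:main}.
Conversely, given $N$, take $n$ from Lemma~\ref{l:scales}.
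Then \eqref{eq:lower} gives $p_X(N)\le s_n=O(f(K^2N))=O(f(N))$.
\end{proof}

This covers, for example, $f(N)=N^\alpha$ and $f(N)=N\log(N+1)$.
With $f(N)=N$, it characterizes all subshifts of linear complexity, including those with infinitely many periodic orbits.

\subsection{Topological rank}

Consider sequences of clopen Kakutani--Rokhlin partitions of an infinite minimal subshift that successively refine each other, generate the topology, and have bases decreasing to a point.
The \emph{topological rank} is the least $r$ for which there is such a sequence with at most $r$ towers in each partition.
Donoso, Durand, Maass and Petite \cite[Theorem 5.5]{DDMP21} proved that it is finite under nonsuperlinear complexity, with a bound exponential in the slope.

\begin{cor}
The topological rank of an infinite minimal subshift $X$ is at most $840\liminf p_X(N)/N$.
\end{cor}

\begin{proof}
Let $d>\liminf p_X(N)/N$.
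By Proposition~\ref{p:codings}(5), $t_n\le280d$ for infinitely many $n$.
For these $n$, the subshift $Z_n$ has at most $t_n+\#\cB_n\le3t_n\le840d$ words of length two.
Since $X$ has no periodic points, Proposition~\ref{p:codings}(2) gives $\min_{b\in\cB_n}\|b\|\to\infty$.

Take a clopen Kakutani--Rokhlin partition, and $\rho$ so large that $x_{[-\rho,\rho]}$ determines the atom containing $x$.
Let $w=x_{[-\rho,\rho]}$ for some $x$ in its base.
For a large $n$ as above, every word $\tau_{[0,n)}(b)$ contains $w$, by minimality.
Mark the center of one occurrence of $w$ in each of these words.

The points whose level $n$ factorization has a mark at the origin form a clopen set $V$.
It lies in the old base and in a single cylinder of radius $\rho$.
Partition $V$ according to the letter $b$ covering the origin and the next letter $c$.
This gives a Kakutani--Rokhlin partition with base $V$ and at most $840d$ towers.
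Both marks in $\tau_{[0,n)}(bc)$ have at least $\rho$ symbols on each side, so every atom determines $x_{[-\rho,\rho]}$.
In particular, the new partition refines the old one.
Iterating with $\rho\to\infty$ proves the corollary.
\end{proof}

A partition with $k$ towers whose atoms determine $x_0$ gives a tiling by $k$ words.
So Proposition~\ref{p:sharp} shows that this bound is also optimal up to the constant factor.

\end{document}
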